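\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[Locality of the Effective Hamiltonian]{Locality of the Effective Hamiltonian for Quantum Spin Systems at High Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the logarithm of a reduced quantum Gibbs state. Above a temperature independent of the volume, and with no commutativity assumption, we prove that it is a sum of terms which decay exponentially with the diameter of their support. We also show that exponential decay with the cardinality of the support, which holds for classical spins, fails on the square lattice at arbitrarily high temperatures.
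\end{abstract}

\maketitle

\section{Introduction}

A quantum spin system in equilibrium is described by the Gibbs state $\rho=e^{-\beta H}/\tr e^{-\beta H}$, where $H$ is a sum of local terms. An observer confined to a region $A$ sees the reduced state $\rho_A$. The effective Hamiltonian problem asks whether $\rho_A$ is again the Gibbs state of a local interaction, that is, whether $\log\rho_A$ is a sum of terms which decay with the size of their support. Up to normalization, this operator is also called the entanglement Hamiltonian or the Hamiltonian of mean force. Its locality is closely tied to the Markov property of $\rho$, and is needed in order to define real-space renormalization maps.

For classical spins the answer is affirmative at high temperature~\cite{GP,Israel}. For noncommuting interactions the classical proof breaks down, because the cluster expansion has to be applied to the logarithm of an operator. Here we settle the high-temperature problem, and find that the answer depends on how size is measured. Exponential decay in the diameter of the support holds for every finite-range Hamiltonian, every region and every dimension. Exponential decay in the number of sites is false in two dimensions.

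Locality at high temperature was asserted by Kuwahara, Kato and Brand\~ao~\cite{KKB}, but their convergence argument contains a gap. Bluhm, Capel and P\'erez-Hern\'andez~\cite{BCP} discuss this gap and prove locality, in both senses, under a commutation hypothesis. Commuting models subject to noise are studied in~\cite{ZG}. Kuwahara~\cite{Kuwahara} obtains results at all temperatures for chains and for small regions. Decay of the conditional mutual information was proved by Chen and Rouz\'e~\cite{CR} at all temperatures, with a prefactor exponential in the size of a region, and by Bakshi, Liu, Moitra and Tang~\cite{BLMT} at high temperature, with a polynomial prefactor. The last two results bound an expectation value and do not produce an effective Hamiltonian. To our knowledge, the general problem has remained open.

Our method has a parallel in inverse scattering. Moskow and Schotland~\cite{MS} consider data given by a Born series with geometrically bounded terms. They expand the unknown in powers of the data, inverting only the linear term, and control the resulting recursion by a scalar majorant. We work with $\log\rho_A$ as the unknown and with conjugation by $\rho_A$ as the data. Here the inverse series need not converge in norm, and we apply a majorant to commutators, on which the data act like a small scalar matrix.

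Section~2 constructs the Born series for the data. Section~3 contains the inversion and the main results on convergence, stability and approximation error. These are specialized to lattices in Section~4, and the counterexample is given in Section~5. Section~6 extends the positive results to arbitrary local channels.

\section{Forward Problem}

Let $\Lambda$ be a finite, totally ordered set of sites with a metric $d$. Each site carries a finite-dimensional Hilbert space, and $\A_X$ denotes the algebra of operators which act trivially outside $X\subset\Lambda$. We write $\re b=(b+b^*)/2$. The Hamiltonian is $H=\sum_{Y\ne\emptyset}h_Y\neq0$, where $h_Y=h_Y^*\in\A_Y$. For $\beta>0$ we put
\begin{equation}
\label{mu}
\mu=\beta\max_{x\in\Lambda}\sum_{Y\ni x}5^{|Y|}e^{\diam Y}\|h_Y\| \ .
\end{equation}
In this section and the next we assume that $\mu\le1/5$.

Let $\N=\bigotimes_x\N_x$, where $\N_x$ is a unital completely positive map on the operators at site $x$. Such maps, and their tensor products, are contractions in the operator norm. An example is the normalized partial trace $E_x(b)=\int UbU^*dU$, where $dU$ is Haar measure on the unitaries at $x$. We set $E_X=\prod_{x\in X}E_x$. The operator $Z=\N(e^{-\beta H})$ is positive definite, and our unknown is
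\begin{equation}
\eta=\log Z \ .
\end{equation}
If $\N=E_{\Lambda\setminus A}$, then $\eta$ differs from $\log\rho_A$ by a constant. As data we take
\begin{equation}
\label{data}
\phi(a)=\tfrac12\left(ZaZ^{-1}-Z^{-1}aZ\right) \ .
\end{equation}
The forward problem is to compute $\phi$ from $H$.

We first recall the polymer expansion, as in~\cite{Park}. A sequence $(Y_1,\dots,Y_n)$ is connected if it cannot be split into two nonempty subsequences with disjoint unions. Let $\sum^X$ denote the sum over connected sequences with union $X$, and define
\begin{align*}
w(X)&=\sum_{n\ge1}\frac{(-\beta)^n}{n!}\sum\nolimits^X\N(h_{Y_1}\cdots h_{Y_n}) \ ,\\
v(X)&=\sum_{n\ge1}\frac{\beta^n}{n!}\sum\nolimits^X\|h_{Y_1}\|\cdots\|h_{Y_n}\| \ .
\end{align*}
Then $w(X)\in\A_X$ and $\|w(X)\|\le v(X)$. Moreover, $w(X)$ depends only on the maps $\N_x$ with $x\in X$. For $S\subset\Lambda$ let
\begin{equation}
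\label{polymer}
Z_S=\sum_{\{X_1,\dots,X_m\}}w(X_1)\cdots w(X_m) \ ,
\end{equation}
where the sum runs over families of pairwise disjoint nonempty subsets of $\Lambda\setminus S$, and the empty family contributes $1$. We have $Z=Z_\emptyset$. To see this, expand $e^{-\beta H}$ and split each monomial into its connected components. Distinct components commute, and components of lengths $n_1,\dots,n_m$ can be interleaved in $(n_1+\cdots+n_m)!/(n_1!\cdots n_m!)$ ways. Finally, $\N$ is multiplicative on operators with disjoint supports.

The size of the weights is measured by
\begin{equation}
\label{eps}
\epsilon=\max_x\sum_{X\ni x}4^{|X|}e^{\diam X}v(X) \ .
\end{equation}
To estimate it, put $u(Y)=\beta4^{|Y|}e^{\diam Y}\|h_Y\|$. Let $F_N(S)$ be the sum of $u(Y_1)\cdots u(Y_n)/n!$ over all sequences of length $0\le n\le N$ in which every connected component meets $S$. We claim that $F_N(S)\le e^{\mu|S|}$. This is clear for $N=0$. In a nonempty sequence, single out the members which meet $S$. Every component of the remaining sequence meets the union of these members. By induction and the inequality $4e^\mu<5$,
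\[
F_N(S)\le\sum_{m\ge0}\frac1{m!}\Big(\sum_{Y\cap S\ne\emptyset}u(Y)e^{\mu|Y|}\Big)^m\le e^{\mu|S|} \ .
\]
Cardinality and diameter are both subadditive along connected sequences. Taking $S=\{x\}$ therefore gives our first estimate.

\begin{lemma}
\label{lem_eps}
The constant in (\ref{eps}) satisfies $\epsilon\le e^\mu-1<1/4$.
\end{lemma}

Next we expand $g(S)=Z_SZ^{-1}$. Let $x$ be the first site of $S\ne\emptyset$. Sorting the families in $Z_{S\setminus\{x\}}$ according to the member which contains $x$, if there is one, we find that
\begin{equation}
\label{KS}
g(S)=g(S\setminus\{x\})-\sum_{X\cap S=\{x\}}w(X)g(S\cup X) \ ,\qquad g(\emptyset)=1 \ .
\end{equation}
This is the equation of Gruber and Kunz~\cite{GK}, with operator coefficients. In the norm $\max_S2^{-|S|}\|g(S)\|$, its right side is a contraction with constant at most $(1+\epsilon)/2$. We iterate, starting from the function which equals $1$ at $\emptyset$ and $0$ elsewhere, and collect terms by their degree in $w$. The result is the Born series
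\begin{equation}
\label{Born}
g(S)=\sum_{j\ge0}(-1)^j\sum_{X_1,\dots,X_j}\Pi_S(X_1,\dots,X_j)\,w(X_1)\cdots w(X_j) \ .
\end{equation}
The coefficient $\Pi_S$ counts the ways of passing from $S$ to $\emptyset$ by the two kinds of step in (\ref{KS}), adjoining $X_1,\dots,X_j$ in that order. It is a nonnegative integer independent of $w$. It vanishes unless each $X_i$ meets $S\cup X_1\cup\dots\cup X_{i-1}$.

To bound these coefficients, run the same iteration with $w(X)$ replaced by the number $-p(X)$, where $p(X)=2^{|X|}e^{\diam X}v(X)/\epsilon$. All terms are then nonnegative. Since $\sum_{X\ni x}2^{|X|}p(X)\le1$, induction shows that every iterate is at most $2^{|S|-1}+2^{|S|-1}=2^{|S|}$. This proves the following lemma.

\begin{lemma}
\label{lem_Born}
The series (\ref{Born}) converges absolutely, and
\[
\sum_{X_1,\dots,X_j}\Pi_S(X_1,\dots,X_j)\prod_{i=1}^j2^{|X_i|}e^{\diam X_i}v(X_i)\le2^{|S|}\epsilon^j \ .
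\]
\end{lemma}

By a chain at $x$ we mean a sequence $c=(X_0,\dots,X_j)$ with $j\geq0$ and $x\in X_0$. Its support is $\bar c=\bigcup_iX_i$ and its weight is
\[
m(c)=\Pi_{X_0}(X_1,\dots,X_j)\,v(X_0)\cdots v(X_j) \ .
\]
Let $N_y(c)$ be the number of indices $i$ with $y\in X_i$, and define
\begin{equation}
\label{def_M}
M_{xy}=4\sum_{c\text{ at }x}m(c)N_y(c) \ ,\qquad \|M\|_d=\max_x\sum_y|M_{xy}|e^{d(x,y)} \ .
\end{equation}
The matrix $M$ does not depend on $\N$, and the norm $\|\cdot\|_d$ is submultiplicative. If $m(c)\ne0$, then $c$ is connected. Since $n\le2^{n-1}$ for integers $n\ge1$, we then have
\[
\sum_yN_y(c)e^{d(x,y)}\le\frac12\prod_{i=0}^j2^{|X_i|}e^{\diam X_i} \ .
\]
Lemmas~\ref{lem_eps} and~\ref{lem_Born} now yield
\[
\|M\|_d\le\frac{2\epsilon}{1-\epsilon}\le\frac{2(e^\mu-1)}{2-e^\mu}\le3\mu \ .
\]
The last inequality holds at $\mu=0$ and $\mu=1/5$, and in between by convexity.

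We also need the symmetry of $M$. Let $z_S$ be the sum (\ref{polymer}) with the scalar weights $-v(X)$. If $z_\emptyset$ were zero, then $z_S$ would solve the homogeneous form of (\ref{KS}) and would vanish identically, although $z_\Lambda=1$. Hence (\ref{Born}) applies to $z_S/z_\emptyset$. Regard the $v(X)$ as independent variables and let $D_x=\sum_{X\ni x}v(X)\,\partial/\partial v(X)$. Then
\[
-D_x\log|z_\emptyset|=\sum_{X\ni x}v(X)\frac{z_X}{z_\emptyset}=\sum_{c\text{ at }x}m(c) \ .
\]
Since $D_ym(c)=N_y(c)m(c)$, it follows that $M_{xy}=-4D_yD_x\log|z_\emptyset|$. The operators $D_x$ commute, so we arrive at

\begin{lemma}
\label{lem_M}
The matrix $M$ is symmetric and $\|M\|_d\le3\mu$.
\end{lemma}

The dependence of an operator $b$ on the site $y$ will be measured by
\[
\delta_y(b)=\sup\{\|[U,b]\| : U\in\A_{\{y\}}\text{ unitary}\} \ .
\]
Haar averaging gives $\|b-E_yb\|\le\delta_y(b)$, and telescoping gives
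\begin{equation}
\label{Poincare}
\|b-E_Xb\|\le\sum_{y\in X}\delta_y(b) \ .
\end{equation}
As $E_Xb$ commutes with $\A_X$, we get $\|[O,b]\|\le2\|O\|\sum_{y\in X}\delta_y(b)$ for $O\in\A_X$.

We say that $O$ is \emph{dominated at $x$} if $O=\sum_{c\text{ at }x}O_c$, with $O_c\in\A_{\bar c}$ and $\|O_c\|\le2m(c)$. This property is preserved by adjoints, changes of sign and averages. By (\ref{Born}), it is enjoyed by every operator
\begin{equation}
\label{dominated}
\sum_{X\ni x}b(X)g(X) \ ,\qquad b(X)\in\A_X \ ,\quad\|b(X)\|\le2v(X) \ .
\end{equation}
Now let $a\in\A_{\{x\}}$ with $\|a\|\le1$. From the identity
\begin{equation}
\label{split}
Z=Z_{\{x\}}+\sum_{X\ni x}w(X)Z_X
\end{equation}
we see that $R(a)=[Z,a]Z^{-1}$ has the form (\ref{dominated}) with $b(X)=[w(X),a]$. Furthermore, $\phi(a)=\frac12(R(a)-R(a^*)^*)$. Together with (\ref{def_M}), these observations give

\begin{proposition}
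\label{prop}
If $O$ is dominated at $x$, then for every site $y$ and every operator $b$,
\[
\|O\|\le\tfrac12M_{xx} \ ,\qquad\delta_y(O)\le M_{xy} \ ,\qquad\|[O,b]\|\le\sum_zM_{xz}\delta_z(b) \ .
\]
If $a\in\A_{\{x\}}$ and $\|a\|\le1$, then $\phi(a)$ is dominated at $x$.
\end{proposition}

\section{Inverse Series}

The inverse problem is to pass from the locality of $\phi$ to that of $\eta$. Let $\LL=[\eta,\cdot\,]$, and let $\tau_t=e^{it\LL}$ be conjugation by the unitary $e^{it\eta}$. The data are a power series in $\eta$ whose linear term is $\LL$:
\begin{equation}
\phi=\sinh\LL=\LL+\frac1{3!}\LL^3+\cdots \ .
\end{equation}
To invert this series we use the probability density $\kappa(s)=\frac\pi4\cosh^{-2}(\pi s/2)$, whose Fourier transform is
\begin{equation}
\label{kappa}
\int_{\mathbb R}\kappa(s)e^{is\omega}ds=\frac{\omega}{\sinh\omega} \ ,\qquad|\operatorname{Im}\omega|<\pi \ .
\end{equation}
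This density appears in~\cite{SBT}, and similar time averages underlie quantum belief propagation~\cite{Hastings}. Since $\LL$ is diagonalizable with real eigenvalues, $\LL=\int\kappa(s)\tau_s\phi\,ds$. Consequently
\begin{equation}
\label{integral}
\tau_t=I+i\int_0^t\!\int_{\mathbb R}\kappa(s)\,\tau_{u+s}\,\phi\;ds\,du \ .
\end{equation}
Inserting an expansion in powers of the data into (\ref{integral}) and comparing orders, we obtain the inverse series
\begin{equation}
\label{inverse}
\tau_t=\sum_{j\ge0}p_j(t)\phi^j \ ,\qquad p_0=1 \ ,\quad p_{j+1}(t)=i\int_0^t(\kappa*p_j)(u)\,du \ .
\end{equation}
Its derivative at $t=0$ gives $\LL=\phi-\phi^3/6+\cdots$.

The series (\ref{inverse}) is only formal, since the spectral radius of $\phi$ can be exponentially large in $|\Lambda|$. We will use the exact equation (\ref{integral}) together with a majorant of the recursion. For $f\ge0$ put
\[
(\T f)(t)=\Big|\int_0^t(\kappa*f)(u)\,du\Big| \ ,\qquad\K_j=\T^j1 \ .
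\]
The map $\T$ is additive and monotone, and each $\K_j$ is even. By (\ref{kappa}) with $\omega=i\pi/2$, convolution with $\kappa$ multiplies $\cosh(\pi t/2)$ by $\pi/2$. Hence $\T$ maps $\cosh(\pi t/2)$ to $|\sinh(\pi t/2)|$, and induction gives

\begin{lemma}
\label{lem_K}
For all $j\ge0$ and all real $t$, we have $\K_j(t)\le\cosh(\pi t/2)$.
\end{lemma}

Our main results are expressed through the matrix
\begin{equation}
\label{def_J}
J=\sum_{j\ge1}M^j \ ,\qquad\|J\|_d\le\frac{3\mu}{1-3\mu}\le\frac32 \ .
\end{equation}
It is symmetric, has nonnegative entries, and depends only on the numbers $\beta\|h_Y\|$.

\begin{theorem}[Convergence of the majorant series]
\label{thm1}
Let $\mu\le1/5$. For every operator $b$, every site $x$ and every real $t$,
\[
\delta_x(\tau_tb)\le\sum_{j\ge0}\K_j(t)\sum_y(M^j)_{xy}\delta_y(b)\le\cosh\Big(\frac{\pi t}2\Big)\sum_y(I+J)_{xy}\delta_y(b) \ .
\]
\end{theorem}

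\begin{proof}
Put $f_x(t)=\delta_x(\tau_{-t}b)$. This is the supremum of $\|[\tau_tU,b]\|$ over the unitaries $U$ at $x$. It is continuous in $t$ and at most $2\|b\|$. Because $\tau_u$ is an isometric automorphism, Proposition~\ref{prop} gives
\[
\|[\tau_u\phi(U),b]\|=\|[\phi(U),\tau_{-u}b]\|\le\sum_yM_{xy}f_y(u) \ .
\]
Apply (\ref{integral}) to $U$, take the commutator with $b$, and then take the supremum over $U$. We obtain
\begin{equation}
\label{recursion}
f_x(t)\le\delta_x(b)+\sum_yM_{xy}(\T f_y)(t) \ .
\end{equation}
Iterating this inequality $N$ times, we find that
\[
f_x(t)\le\sum_{j<N}\K_j(t)\sum_y(M^j)_{xy}\delta_y(b)+2\|b\|(3\mu)^N\K_N(t) \ .
\]
The last term tends to zero by Lemma~\ref{lem_K}. The same lemma gives the second inequality of the theorem.
\end{proof}

\begin{remark}
If $b\in\A_Y$, the bound is at most $5\|b\|\cosh(\pi t/2)e^{-d(x,Y)}$. This is a Lieb--Robinson estimate~\cite{LR} for the dynamics generated by $\eta$, obtained before anything is known about the locality of $\eta$.
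\end{remark}

We turn to the response of $\eta$ to local changes of the map $\N$. For $S\subset\Lambda$ define
\begin{equation}
\label{eta_S}
\eta(S)=\log\Big[\Big(\bigotimes_{x\in S}\N_x\otimes\bigotimes_{x\notin S}E_x\Big)(e^{-\beta H})\Big]\in\A_S \ .
\end{equation}
Thus $\eta(\Lambda)=\eta$, and $\eta(\emptyset)$ is a constant. Unions will be written by juxtaposition, so that $Sx=S\cup\{x\}$.

\begin{theorem}[Stability]
\label{thm2}
Let $\mu\le1/5$ and let $x,y$ be distinct sites outside $S$. Then
\[
\|\eta(Sxy)-\eta(Sx)-\eta(Sy)+\eta(S)\|\le J_{xy} \ .
\]
In addition, $\|\eta(Sx)-\eta(S)\|\le3\mu/2$ whenever $x\notin S$.
\end{theorem}

\begin{proof}
For any smooth family of positive definite operators $Z=e^\eta$, Duhamel's formula reads $(\partial Z)Z^{-1}=\int_0^1e^{u\LL}(\partial\eta)\,du$. The self-adjoint part of the right side is $(\sinh\LL/\LL)\,\partial\eta$. By (\ref{kappa}), the linearized problem is therefore solved by
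\begin{equation}
\label{linear}
\partial\eta=\int\kappa(u)\,\tau_u\big(\re[(\partial Z)Z^{-1}]\big)\,du \ .
\end{equation}

In the definition of $\eta(S)$, replace the maps at $x$ and $y$ by $(1-s)E_x+s\N_x$ and $(1-t)E_y+t\N_y$, where $0\le s,t\le1$. These maps are unital and completely positive. All previous estimates thus hold for the resulting $Z$, $\eta$ and $\tau$, with the same matrix $M$. The derivative $\partial_sw(X)$ vanishes unless $x\in X$, and $\partial_tw(X)$ vanishes unless $y\in X$. Both have norm at most $2v(X)$, while $\|\partial_s\partial_tw(X)\|\le4v(X)$. It follows from (\ref{split}) that
\[
P=\re[(\partial_sZ)Z^{-1}]=\re\sum_{X\ni x}\partial_sw(X)\,g(X)
\]
is dominated at $x$. Likewise $Q=\re[(\partial_tZ)Z^{-1}]$ is dominated at $y$. Formula (\ref{linear}) gives $\|\partial_s\eta\|\le M_{xx}/2$. This proves the last assertion, for which the site $y$ is not needed.

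We now differentiate (\ref{linear}) once more, and obtain
\begin{equation}
\label{second}
\partial_t\partial_s\eta=\int\kappa(u)\Big(\tau_u(\partial_tP)+i\int_0^u[\tau_{u'}(\partial_t\eta),\tau_uP]\,du'\Big)du \ .
\end{equation}
In the Born series for $P$, the chain $c$ carries the product $\partial_sw(X_0)\,w(X_1)\cdots w(X_j)$. Its $t$-derivative has at most $N_y(c)$ nonzero terms, each of norm at most $4v(X_0)\cdots v(X_j)$. Hence $\|\partial_tP\|\le M_{xy}$. For the commutator we use Proposition~\ref{prop}, Theorem~\ref{thm1} and the symmetry of $M$:
\[
\|[P,\tau_uQ]\|\le\cosh\Big(\frac{\pi u}2\Big)\big(M(I+J)M\big)_{xy}=\cosh\Big(\frac{\pi u}2\Big)(J-M)_{xy} \ .
\]
Since $\partial_t\eta=\int\kappa(u'')\tau_{u''}Q\,du''$, we deduce that
\[
\|[\tau_{u'}(\partial_t\eta),\tau_uP]\|\le\frac\pi2\cosh\Big(\frac{\pi(u-u')}2\Big)(J-M)_{xy} \ .
\]
Inserting these bounds into (\ref{second}) and noting that $\int\kappa(u)|\sinh(\pi u/2)|\,du=1$, we get
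\[
\|\partial_t\partial_s\eta\|\le M_{xy}+(J-M)_{xy}=J_{xy} \ .
\]
Integration over $0\le s,t\le1$ completes the proof.
\end{proof}

The local terms of $\eta$ can now be written down by adding one site at a time, as in the Markov entropy decomposition~\cite{PH}. For $0<r\le\infty$ let
\[
S_{x,r}=\{y<x : d(x,y)<r\} \ ,\qquad\eta_{x,r}=\eta(S_{x,r}\,x)-\eta(S_{x,r}) \ ,
\]
and put $\eta_x=\eta_{x,\infty}$. The operator $\eta_{x,r}$ is self-adjoint and is supported in the open ball of radius $r$ about $x$.

\begin{theorem}[Locality and approximation error]
\label{thm3}
Let $\mu\le1/5$ and let $\N$ be any tensor product of unital completely positive maps. Then
\[
\log\N(e^{-\beta H})=\eta(\emptyset)+\sum_{x\in\Lambda}\eta_x \ ,
\]
where, for all $x$ and all $r>0$,
\[
\|\eta_x\|\le\frac{3\mu}2 \ ,\qquad\|\eta_x-\eta_{x,r}\|\le\frac{3\mu}{1-3\mu}\,e^{-r} \ .
\]
In particular, this applies to $\log\rho_A$, up to a constant, for every $A\subset\Lambda$.
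\end{theorem}

\begin{proof}
The sum telescopes, and the bound on $\eta_x$ is part of Theorem~\ref{thm2}. To pass from $\eta_{x,r}$ to $\eta_x$, adjoin the sites $y<x$ with $d(x,y)\ge r$ to $S_{x,r}$ one after another. By Theorem~\ref{thm2}, adjoining $y$ changes the operator by at most $J_{xy}$. The total change is at most $e^{-r}\|J\|_d$.
\end{proof}

Take each $\N_x$ to be the identity. Then $\eta(S)-\log\rho_S$ equals $\log\tr e^{-\beta H}$ minus the sum of the logarithms of the dimensions at the sites outside $S$. These constants cancel in second differences. Telescoping over the sites of two sets $A$ and $C$, we obtain

\begin{corollary}
\label{cor}
Let $\mu\le1/5$ and let $A,B,C$ be disjoint subsets of $\Lambda$, not necessarily covering it. Then
\[
\|\log\rho_{ABC}+\log\rho_B-\log\rho_{AB}-\log\rho_{BC}\|\le\sum_{x\in A}\sum_{y\in C}J_{xy} \ .
\]
The same bound holds for the conditional mutual information $I(A:C|B)$, which is the expectation of this operator in the state $\rho$.
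\end{corollary}

\begin{remark}
Suppose that $ABC=\Lambda$. Applying $E_C$ to the operator in Corollary~\ref{cor} shows that $\log\rho_{AB}+\beta E_C(H)$ lies within the same distance of $\A_B$. Thus the interaction created by tracing out $C$ is concentrated near $C$.
\end{remark}

\section{Lattice Systems}

We now evaluate the constants when $\Lambda$ is a connected graph with graph distance $\dist$. Suppose that $\sum_{Y\ni x}\|h_Y\|\le h_0$ for all $x$, and that every nonzero term acts on at most $k$ sites and has graph diameter at most $r_0\ge1$. Put
\begin{equation}
\label{beta0}
\beta_0=\frac1{5^{k+1}h_0} \ ,\qquad\zeta=(\beta/\beta_0)^{1/r_0} \ .
\end{equation}
For $\beta<\beta_0$, the metric $d=\log(1/\zeta)\dist$ gives $\mu\le1/5$, and (\ref{def_J}) becomes
\begin{equation}
\label{J_lattice}
\sum_yJ_{xy}\,\zeta^{-\dist(x,y)}\le\frac32 \ .
\end{equation}
In the proof of Theorem~\ref{thm3}, adjoin the sites $y$ in order of their distance from $x$, and group together those at equal distance. This yields
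\begin{equation}
\label{interaction}
\log\rho_A=\text{const}+\sum_{x\in A}\sum_{r\ge0}\Phi_{x,r} \ ,\qquad\|\Phi_{x,r}\|\le\frac32\Big(\frac\beta{\beta_0}\Big)^{r/r_0} \ ,
\end{equation}
where $\Phi_{x,r}$ is self-adjoint and acts on the sites of $A$ within distance $r$ of $x$. The estimate is uniform in $\Lambda$, in $A$ and in the local dimensions.

Let $\partial A$ consist of the sites of $A$ which have a neighbor outside $A$, and let $\Gamma=\max_z\sum_x\zeta^{\dist(x,z)}$. A shortest path from $x\in A$ to $C$ visits some $z\in\partial A$, so that $\dist(x,C)\ge\dist(x,z)+\dist(A,C)$. By (\ref{J_lattice}) and the symmetry of $J$, the bound in Corollary~\ref{cor} is therefore at most
\begin{equation}
\frac32\,\Gamma\min(|\partial A|,|\partial C|)\Big(\frac\beta{\beta_0}\Big)^{\dist(A,C)/r_0} \ .
\end{equation}
On subgraphs of $\mathbb Z^n$, the constant $\Gamma$ is bounded independently of the volume for every $\beta<\beta_0$. On graphs of degree at most $D$, this is so when $\zeta<1/D$.

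Long-range interactions are covered by the metric $d=\alpha\log(1+\dist)$ with $\alpha>0$. If
\[
\beta\max_x\sum_{Y\ni x}5^{|Y|}\Big(1+\max_{y,z\in Y}\dist(y,z)\Big)^\alpha\|h_Y\|\le\frac15 \ ,
\]
then truncating $\eta_x$ at graph distance $r$ costs at most $\frac32(1+r)^{-\alpha}$. The bound in Corollary~\ref{cor} is at most $\frac32\min(|A|,|C|)(1+\dist(A,C))^{-\alpha}$.

\section{Decay in the Number of Sites}

For classical spins the cluster expansion gives more than (\ref{interaction}). It produces a decomposition
\begin{equation}
\label{strong}
\eta=\sum_X\Phi_X \ ,\qquad\Phi_X\in\A_X \ ,\qquad\max_x\sum_{X\ni x}e^{\alpha|X|}\|\Phi_X\|\le C_0 \ ,
\end{equation}
with $\alpha>0$. A bound of this type is obtained in~\cite{BCP} under the commutation hypothesis, and on a chain it follows from (\ref{interaction}). We show that it fails in the plane, even when a single spin is traced out.

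Place qubits on the square $\{1,\dots,L\}^2$ and at one further site $o=(0,1)$. Let $n_x$ be the projection onto the state $|1\rangle$ at $x$, and let $\mathsf f_x$ exchange $|0\rangle$ and $|1\rangle$. For $0\le\lambda\le1$ define
\begin{align}
\label{H0}
H_0&=\sum_{i,j=1}^Ln_{i-1,j}\,n_{i,j-1}\,\mathsf f_{i,j}\,(1-n_{i+1,j})(1-n_{i,j+1}) \ ,\\
\label{H}
H&=H_0+\lambda(2n_o-1)a \ ,\qquad a=1-n_{1,1} \ .
\end{align}
In (\ref{H0}), factors which refer to sites outside the square are omitted. This is a quantum model of corner growth; compare~\cite{Balducci}. Section~4 applies with $k=5$, $r_0=2$ and $h_0=6$.

\begin{theorem}[Failure of decay in cardinality]
\label{thm4}
Fix any $0<\beta<\beta_0$. There are no constants $\alpha>0$ and $C_0$ such that $\eta=\log E_o(e^{-\beta H})$ admits a decomposition (\ref{strong}) for all $L$ and all $0\le\lambda\le1$.
\end{theorem}

\begin{proof}
Suppose that such constants exist. Below, $C$ and the implied constants are independent of $L$ and $\lambda$. Let $n=\sum_{i,j=1}^Ln_{i,j}$. The part of an operator $b$ which changes $n$ by $m$ is
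\[
b^{(m)}=\frac1{2\pi}\int_0^{2\pi}e^{-im\theta}e^{i\theta n}\,b\,e^{-i\theta n}\,d\theta \ .
\]
Passing from $b$ to $b^{(m)}$ does not increase the norm, the support or any $\delta_x$.

We first estimate $V=\eta+\beta H_0$. In the notation (\ref{eta_S}), with all $\N_x$ equal to the identity,
\[
V=\eta(\Lambda\setminus\{o\})-\eta(\Lambda)-\beta\lambda(2n_o-1)a \ .
\]
Theorem~\ref{thm2} shows that $\|V\|\le C$. For $x\ne o,(1,1)$, it also shows that $V$ is within $J_{ox}$ of an operator acting trivially at $x$. Hence $\delta_x(V)\le C\zeta^{\dist(o,x)}$ for all $x$. On the other hand, for $|m|\ge2$ we have $V^{(m)}=\sum_{|X|\ge|m|}\Phi_X^{(m)}$, so that $\delta_x(V^{(m)})\le2C_0e^{-\alpha|m|}$. Since $V^{(m)}$ is traceless, (\ref{Poincare}) and the geometric mean of these two bounds give
\begin{equation}
\label{Vm}
\|V^{(m)}\|\le\sum_x\delta_x(V^{(m)})\le Ce^{-\alpha|m|/2} \ .
\end{equation}
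After enlarging $C$, the final bound holds for $|m|\le1$ as well.

Next we expand in $\lambda$. Let $\Y_L$ be the span of the configurations whose occupied sites form a Young diagram in the square, and let $e_0$ be the empty diagram. This subspace is invariant under $H_0$, $a$ and $n$, and we restrict to it. There $a$ is the projection onto $e_0$, and $H_0$ adds or removes one box in all possible ways. Let $\Y\supset\Y_L$ be the Hilbert space with all Young diagrams as an orthonormal basis. Let $\mathsf u$ add a box and $\mathsf u^*$ remove one, in all possible ways. On finite linear combinations of diagrams, $\mathsf u^*\mathsf u-\mathsf u\mathsf u^*=1$; see~\cite{Stanley}. The vectors $e_j=\mathsf u^je_0/\sqrt{j!}$ are therefore orthonormal, and $ne_j=je_j$. We identify them with the normalized Hermite polynomials in $L^2(\gamma)$, where $\gamma$ is the standard Gaussian measure in a variable $\xi$. Then $e_0=1$, and $\mathsf u+\mathsf u^*$ becomes multiplication by $\xi$.

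Now $H_0$ is the compression of $\mathsf u+\mathsf u^*$ to $\Y_L$, and the latter has nonnegative entries. Thus $\|H_0^je_0\|\le\|\xi^j\|_{L^2(\gamma)}$, and $H_0^je_0=\xi^j$ when $j\le L$. Summing the exponential series, we see that
\begin{equation}
\label{limit}
\lim_{L\to\infty}e^{zH_0}e_0=e^{z\xi} \quad\text{in }\Y\text{ for all }z\in\mathbb C \ .
\end{equation}
These vectors are bounded uniformly in $L$ on the strip $|\re z|\le\beta$, since their norms depend only on $\re z$. In particular, the rank-one operators $a(s)=e^{-sH_0}ae^{sH_0}$ are uniformly bounded for $0\le s\le\beta$.

We have $Z=e^\eta=\frac12\sum_\pm e^{-\beta(H_0\pm\lambda a)}$. The Dyson series, which may be differentiated term by term, gives
\[
Ze^{\beta H_0}=1+\lambda^2G+O(\lambda^4) \ ,\qquad G=\int_{0<s_1<s_2<\beta}a(s_1)a(s_2)\,ds_1ds_2 \ .
\]
Hence $(\partial_\lambda Z)Z^{-1}=2\lambda G+O(\lambda^3)$ for $\lambda\le\lambda_0$, where $0<\lambda_0\le1$ is independent of $L$. Since $V=0$ at $\lambda=0$, (\ref{linear}) implies that $\|V\|=O(\lambda^2)$ on $\Y_L$. It follows that $\|e^{iu\eta}-e^{-iu\beta H_0}\|\le C|u|\lambda^2$. A second application of (\ref{linear}) yields
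\[
V=\lambda^2T_L+O(\lambda^4) \ ,\qquad T_L=\int\kappa(u)\,e^{-iu\beta H_0}(\re G)\,e^{iu\beta H_0}\,du \ .
\]
Choosing $\lambda^2=\lambda_0^2e^{-\alpha|m|/4}$ in (\ref{Vm}), we obtain $\|T_L^{(m)}\|\le Ce^{-\alpha|m|/4}$.

The operator $T_L$ is an integral of rank-one operators formed from the vectors in (\ref{limit}). By dominated convergence, it tends in norm to an operator $T$ on $L^2(\gamma)$, and
\begin{equation}
\label{Tm}
\|T^{(m)}\|\le Ce^{-\alpha|m|/4} \ .
\end{equation}
The limit of $G$ has the following kernel with respect to $\gamma$:
\[
G(\xi,\xi')=\int_{0<s_1<s_2<\beta}e^{-s_1\xi+s_2\xi'+(s_2-s_1)^2/2}\,ds_1ds_2 \ .
\]
Put $\omega=\xi-\xi'$. The substitution $(s_1,s_2)\mapsto(\beta-s_2,\beta-s_1)$ shows that $G(\xi',\xi)=e^{\beta\omega}G(\xi,\xi')$. By (\ref{kappa}),
\begin{equation}
\label{kernel}
T(\xi,\xi')=\frac{\beta\omega}{1-e^{-\beta\omega}}\,G(\xi,\xi') \ ,\qquad|T(\xi,\xi')|\le Ce^{2\beta(|\xi|+|\xi'|)} \ .
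\end{equation}

Finally, we test $T$ on the unit vectors
\[
\psi_z=e^{-|z|^2/2}\sum_{j\ge0}\frac{z^je_j}{\sqrt{j!}}=e^{z\xi-z^2/2-|z|^2/2} \ ,
\]
and set $\Psi(z)=\langle\psi_z,T\psi_z\rangle$. If $p=\re z$, then $|\psi_z(\xi)|=e^{p\xi-p^2}$, and (\ref{kernel}) gives $|\Psi(z)|\le Ce^{-p^2/2}$. Thus $|\Psi(re^{i\theta})|\le Ce^{-r^2/4}$ for $|\theta|\le\pi/4$. Since $\psi_{re^{i\theta}}=e^{i\theta n}\psi_r$, the Fourier coefficients of $\theta\mapsto\Psi(re^{i\theta})$ are controlled by (\ref{Tm}). This function therefore extends holomorphically to the strip $|\operatorname{Im}\theta|<\alpha/8$, with a bound independent of $r$.

The two-constants theorem says that a holomorphic function bounded by $C$ in a domain, and by $C\varepsilon$ on a part of the boundary, is bounded by $C\varepsilon^h$ at a point where that part has harmonic measure $h$. We apply it to the strip slit along $[-\pi/4,\pi/4]$, at the points $\theta=\pm\pi/2$. We conclude that
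\begin{equation}
\label{Gaussian}
|\Psi(ir)|\le Ce^{-cr^2} \ ,\qquad r\in\mathbb R \ ,
\end{equation}
for some $c>0$. However, $\psi_{ir}=e^{ir\xi}$. Integrating (\ref{kernel}) first over $(\xi+\xi')/2$, we find that $\Psi(ir)=\int e^{-ir\omega}F(\omega)\,d\omega$, where
\[
F(\omega)=\frac{\beta e^{-\omega^2/4}}{2\sqrt\pi}\int_0^\beta\frac{\sinh((\beta-s)\omega/2)}{\sinh(\beta\omega/2)}\,e^{3s^2/4}\,ds \ .
\]
By (\ref{Gaussian}) and Fourier inversion, $F$ extends to an entire function. But $F$ has a pole at $\omega=2\pi i/\beta$, because $\int_0^\beta\sin(\pi s/\beta)e^{3s^2/4}ds>0$. This contradiction proves the theorem.
\end{proof}

\section{General Channels}

The results of Section~3 persist for local maps which are not unital, at the price of a change in the constants. Examples are amplitude damping and, if each block is regarded as a site, block-spin transformations.

Let $\N_x$ be a nonzero completely positive map from the operators at $x$ to the operators on a space of dimension at most $q$. The symbols $\A_X$ and $\delta_x$ now refer to the output spaces. We restrict each output space to the range of $\sigma_x=\N_x(1)$, on which every output is supported. Then $\sigma_x$ is invertible, and we let $\chi^2$ bound the condition numbers of all the $\sigma_x$. In place of $\mu\le1/5$ we assume that
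\begin{equation}
\label{mu_prime}
\mu'=q^2\beta\max_x\sum_{Y\ni x}(5\chi)^{|Y|}e^{\diam Y}\|h_Y\|\le\frac15 \ .
\end{equation}

The maps $\tilde\N_x=\sigma_x^{-1/2}\N_x(\cdot)\sigma_x^{-1/2}$ are unital. With $\sigma=\bigotimes_x\sigma_x$ and $\tilde Z=\tilde\N(e^{-\beta H})$, we have
\[
Z=\N(e^{-\beta H})=\sigma^{1/2}\tilde Z\sigma^{1/2}=W\sigma=\sigma W^* \ ,\qquad W=\sigma^{1/2}\tilde Z\sigma^{-1/2} \ .
\]
The invertible operator $W$ has an expansion (\ref{polymer}) with weights of norm at most $\chi^{|X|}v(X)$. The Born series and its estimates did not use self-adjointness of the weights. They therefore apply to $W$, provided that $M$ is built from $\chi^{|X|}v(X)$. We obtain $\|q^2M\|_d\le3\mu'$, and $R(a)=[W,a]W^{-1}$ is dominated at $x$ for every $a\in\A_{\{x\}}$ with $\|a\|\le1$.

A unitary $U$ at $x$ is a sum of at most $q^2$ operators $U_\omega$ with $[\log\sigma,U_\omega]=\omega U_\omega$ and distinct real $\omega$. Each $U_\omega$ is a time average of $e^{-i\omega t}\sigma^{it}U\sigma^{-it}$, so that $\|U_\omega\|\le1$. Since $\sigma U_\omega\sigma^{-1}=e^\omega U_\omega$,
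\[
\sinh(\LL-\omega)U_\omega=\tfrac12\big(WU_\omega W^{-1}-(W^*)^{-1}U_\omega W^*\big)=\tfrac12\big(R(U_\omega)-R(U_\omega^*)^*\big) \ ,
\]
which is dominated at $x$. By (\ref{kappa}),
\[
\frac{d}{dt}\tau_t(\sigma^{-it}U\sigma^{it})=i\sum_\omega\int\kappa(s)e^{-i\omega(t+s)}\,\tau_{t+s}\big(\sinh(\LL-\omega)U_\omega\big)\,ds \ .
\]
As $U$ runs through the unitaries at $x$, so does $\sigma^{-it}U\sigma^{it}$. Hence (\ref{recursion}) holds with $q^2M$ in place of $M$, and Theorem~\ref{thm1} follows with the same replacement.

We define $\eta(S)$ by keeping $\sigma$ fixed and replacing $\tilde\N_x$ by the normalized trace for $x\notin S$. In the proof of Theorem~\ref{thm2} we interpolate the unital maps. Then $(\partial Z)Z^{-1}=(\partial W)W^{-1}$, so the bounds on $P$, $Q$ and $\partial_tP$ are unchanged. Moreover, $\eta(S)-\sum_{x\notin S}\log\sigma_x\in\A_S$, so the operators $\eta_{x,r}$ have the same supports as before. If the maps $\N_x$ preserve the trace, this element of $\A_S$ is the logarithm of the marginal of $\N(\rho)$ on $S$, up to constants which again cancel in second differences. We have proved

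\begin{theorem}[General channels]
Under (\ref{mu_prime}), Theorems~\ref{thm1}--\ref{thm3} hold with $M$ replaced by $q^2M$, with $\mu$ replaced by $\mu'$, and with $\eta(\emptyset)=\sum_x\log\sigma_x+\mathrm{const}$. If the maps $\N_x$ preserve the trace, then Corollary~\ref{cor} holds for the state $\N(\rho)$.
\end{theorem}

\section{Discussion}

Some restriction on the temperature is unavoidable, since decimation of the classical Ising model in the plane produces non-Gibbsian measures at low temperature~\cite{EFS}. We have made no attempt to optimize the threshold (\ref{beta0}), and we do not know whether the dependence on $q$ and $\chi$ in (\ref{mu_prime}) can be removed.

Theorem~\ref{thm4} shows that the difficulty in~\cite{KKB} cannot be overcome by a better estimate of the same expansion. If the terms of order $j$ in $\beta$ which meet a given site had total norm at most $(C\beta)^j$, then (\ref{strong}) would follow for small $\beta$, because such terms act on at most $kj$ sites. In the plane, (\ref{interaction}) gives decay at the rate $\exp(-c|X|^{1/2})$, while Theorem~\ref{thm4} excludes the rate $\exp(-c|X|)$. The optimal exponent remains to be found.

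\begin{thebibliography}{99}

\bibitem{BLMT} A. Bakshi, A. Liu, A. Moitra and E. Tang, A Dobrushin condition for quantum Markov chains: rapid mixing and conditional mutual information at high temperature, arXiv:2510.08542.

\bibitem{Balducci} F. Balducci, A. Gambassi, A. Lerose, A. Scardicchio and C. Vanoni, Localization and melting of interfaces in the two-dimensional quantum Ising model, Phys. Rev. Lett. \textbf{129} (2022), 120601.

\bibitem{BCP} A. Bluhm, \'A. Capel and A. P\'erez-Hern\'andez, Strong decay of correlations for Gibbs states in any dimension, arXiv:2401.10147.

\bibitem{CR} C.-F. Chen and C. Rouz\'e, Quantum Gibbs states are locally Markovian, arXiv:2504.02208.

\bibitem{EFS} A. C. D. van Enter, R. Fern\'andez and A. D. Sokal, Regularity properties and pathologies of position-space renormalization-group transformations, J. Stat. Phys. \textbf{72} (1993), 879--1167.

\bibitem{GP} R. B. Griffiths and P. A. Pearce, Mathematical properties of position-space renormalization-group transformations, J. Stat. Phys. \textbf{20} (1979), 499--545.

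\bibitem{GK} C. Gruber and H. Kunz, General properties of polymer systems, Comm. Math. Phys. \textbf{22} (1971), 133--161.

\bibitem{Hastings} M. B. Hastings, Quantum belief propagation: an algorithm for thermal quantum systems, Phys. Rev. B \textbf{76} (2007), 201102.

\bibitem{Israel} R. B. Israel, Banach algebras and Kadanoff transformations, in \emph{Random Fields (Esztergom, 1979)}, North-Holland, 1981.

\bibitem{Kuwahara} T. Kuwahara, Clustering of conditional mutual information and quantum Markov structure at arbitrary temperatures, arXiv:2407.05835.

\bibitem{KKB} T. Kuwahara, K. Kato and F. G. S. L. Brand\~ao, Clustering of conditional mutual information for quantum Gibbs states above a threshold temperature, Phys. Rev. Lett. \textbf{124} (2020), 220601.

\bibitem{LR} E. H. Lieb and D. W. Robinson, The finite group velocity of quantum spin systems, Comm. Math. Phys. \textbf{28} (1972), 251--257.

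\bibitem{MS} S. Moskow and J. C. Schotland, Convergence and stability of the inverse scattering series for diffuse waves, Inverse Problems \textbf{24} (2008), 065005.

\bibitem{Park} Y. M. Park, The cluster expansion for classical and quantum lattice systems, J. Stat. Phys. \textbf{27} (1982), 553--576.

\bibitem{PH} D. Poulin and M. B. Hastings, Markov entropy decomposition: a variational dual for quantum belief propagation, Phys. Rev. Lett. \textbf{106} (2011), 080403.

\bibitem{Stanley} R. P. Stanley, Differential posets, J. Amer. Math. Soc. \textbf{1} (1988), 919--961.

\bibitem{SBT} D. Sutter, M. Berta and M. Tomamichel, Multivariate trace inequalities, Comm. Math. Phys. \textbf{352} (2017), 37--58.

\bibitem{ZG} Y. Zhang and S. Gopalakrishnan, Conditional mutual information and information-theoretic phases of decohered Gibbs states, arXiv:2502.13210.

\end{thebibliography}

\end{document}
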